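\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,esint,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cc}{\mathsf c}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capa}{cap}
\title{Sharp closing rates in Hele-Shaw flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Hele-Shaw flow with a positive source in $\R^d$, at a singular point
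whose blowup vanishes on a $k$-plane, $1\le k\le d-2$. Collins, Kim and Munoz proved
that, a time $\tau$ before the singularity, the zero set is a cylinder of radius
$\tau^{1/2+o(1)}$. We obtain the optimal upper and lower bounds for this radius, for
all such $d$ and $k$. The rates are governed by an integer $\ell\in\{0,\dots,k\}$,
every value of which occurs. If $n=d-k\ge3$, the radius is asymptotic to a multiple of
$\tau^{1/2}|\log\tau|^{-\ell/((n-2)(n+\ell-2))}$. If $n=2$ and $\ell\ge1$, which
includes the pinch-off of a neck in $\R^3$, it is asymptotic to a multiple of
$\tau^{1/2}|\log\tau|^{1/(2\ell)}e^{-\sqrt{|\log\tau|/2}}$. The proof also determines the
second blowup, and the exact rate of convergence to the first, at the anomalous points
in the lower strata of the obstacle problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper concerns the closing of holes in the Hele-Shaw flow
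\begin{equation*}\tag{HS}\label{HS}
 -\Delta p=c\quad\hbox{in }\{p>0\},\qquad
 \hbox{normal velocity}=|\nabla p|\quad\hbox{on }\partial\{p>0\},
\end{equation*}
with a positive source $c$, which arises for instance in tumor growth \cite{PQV}.
Collins, Kim and Munoz \cite[Thm.~1.3]{CKM} showed that, at a singularity which is not
of collision type, the zero set shrinks like the product of an ellipsoid and a
$k$-plane, with $k\le d-2$. For $k=0$ they found its radius $r_\perp$ up to constants.
For $1\le k\le d-2$ they proved that
\begin{equation}\label{old}
 C_\epsilon^{-1}\tau^{\frac12+\epsilon}\le r_\perp\le C\tau^{\frac12}
 \qquad\hbox{for every }\epsilon>0,
\end{equation}
where $\tau$ is the time left before the singularity. We close the gap in
\eqref{old}. Our findings are the following.
\begin{enumerate}[label=(\alph*)]
\item {\it Quantized rates:} each singular point has a rank $\ell\in\{0,\dots,k\}$,
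which determines the asymptotics of $r_\perp$ up to a constant factor, unless $k=d-2$
and $\ell=0$; see Theorem~\ref{thm:rates}.
\item {\it Optimal bounds:} every rank occurs. Hence one cannot take $\epsilon=0$ in
\eqref{old}, and we obtain the best possible replacement for \eqref{old} in every
stratum; see Theorem~\ref{thm:examples} and Corollary~\ref{cor:optimal}.
\item {\it The final profile:} at a point of positive rank, the second blowup is
unique and explicit, and so is the rate at which it appears; see
Theorem~\ref{thm:obstacle}.
\end{enumerate}

\subsection{Setting and standing assumptions}

Let $p$ be a weak solution of \eqref{HS} in the sense of \cite[Def.~3.2]{CKM}, so that
$\rho=\chi_{\{p>0\}}$ solves $\partial_t\rho-\Delta p=c\rho$. Our hypotheses are those
under which \eqref{old} was proved:
\begin{enumerate}[label=(A\arabic*)]
\item $c$ is continuous, and on each strip $\R^d\times[0,t]$ it lies between two
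positive constants and is uniformly Lipschitz in $x$;
\item the initial patch $\Omega_0$ is bounded;
\item $(\partial_tc)^-\in L^1_{\rm loc}([0,\infty);L^q(\R^d))$ for some
$q\in(d/2,\infty]$.
\end{enumerate}
For $t>0$ put
\[
 w(x,t):=\int_0^tp(x,t')\,dt',\qquad \Omega_t:=\{w(\cdot,t)>0\},\qquad
 T(x):=\inf\{t>0:x\in\Omega_t\}.
\]
We write $0\in\Sigma_k(t_0)$ if $0\notin\overline{\Omega_0}$, $T(0)=t_0$, and
$u:=w(\cdot,t_0)$ satisfies $u=p_2+o(|x|^2)$, where $p_2\ge0$ is a quadratic form with
$\Delta p_2=1$ whose zero set $V$ has dimension $k$. Throughout,
\[
 1\le k\le d-2,\qquad n:=d-k,\qquad x=(x',x'')\in V^\perp\times V.
\]
As in \cite{CKM}, we fix small $\alpha,R_0>0$ and define the transverse radius
\[
 r_\perp=r_\perp(\tau):=\sup\{|x'|:x\in B_{R_0}\setminus\Omega_{t_0-\tau},\
 |x'|>\alpha|x''|\}.
\]

\begin{defn}[Rank]
Let $V_0$ be the space of those $e\in V$ for which $\partial_eu=O(|x|^{1+\gamma})$ for
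some $\gamma>0$, and let $V_1$ be its orthogonal complement in $V$. The {\it rank} of
the singular point is $\ell:=\dim V_1$. We write $x_1$ for the projection of $x$ on
$V_1$.
\end{defn}

\subsection{Main results}

We write $f\sim g$ if $f/g\to1$, and $f\asymp g$ if $f/g$ stays between two positive
constants. Constants may depend on the solution and on the singular point.

\begin{thm}[Closing rates]\label{thm:rates}
Assume {\rm(A1)--(A3)}, and let $0\in\Sigma_k(t_0)$ have rank $\ell$. There are
constants $A,C\in(0,\infty)$ such that, as $\tau\downarrow0$:
\begin{enumerate}[label=(\roman*)]
\item if $n\ge3$, then
\[
 r_\perp\sim A\,\tau^{\frac12}\,|\log\tau|^{-\frac{\ell}{(n-2)(n+\ell-2)}};
\]
\item if $n=2$ and $\ell\ge1$, then
\[
 r_\perp\sim A\,\tau^{\frac12}\,|\log\tau|^{\frac1{2\ell}}\,e^{-\sqrt{|\log\tau|/2}};
\]
\item if $n=2$ and $\ell=0$, then
$\tau^{\frac12}|\log\tau|^{-C}\le r_\perp\le C\tau^{\frac12}|\log\tau|^{-\frac12}$.
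\end{enumerate}
\end{thm}

In case (iii) we do not determine the exact rate. That case does not affect the
optimal lower bound below, and its upper bound is attained.

\begin{thm}[Every rank occurs]\label{thm:examples}
Let $1\le k\le d-2$, $0\le\ell\le k$ and $c\equiv1$. There is a smooth bounded initial
patch in $\R^d$ for which the flow develops a point of $\Sigma_k$ of rank $\ell$. If
$k=d-2$ and $\ell=0$, it can be chosen so that
$r_\perp\asymp\tau^{1/2}|\log\tau|^{-1/2}$.
\end{thm}

The two theorems immediately give the sharp form of \eqref{old}.

\begin{cor}[Optimal bounds]\label{cor:optimal}
Assume {\rm(A1)--(A3)} and let $0\in\Sigma_k(t_0)$. For small $\tau$,
\begin{align*}
 C^{-1}\tau^{\frac12}|\log\tau|^{-\frac k{(d-k-2)(d-2)}}&\le r_\perp\le C\tau^{\frac12}
 &&\hbox{if }1\le k\le d-3,\\
 C^{-1}\tau^{\frac12}|\log\tau|^{\frac1{2k}}e^{-\sqrt{|\log\tau|/2}}&\le r_\perp\le
 C\tau^{\frac12}|\log\tau|^{-\frac12}&&\hbox{if }k=d-2\ge1.
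\end{align*}
For every such $d$ and $k$, each bound is attained up to a constant by some solution.
\end{cor}

If one formally lets $\ell\to\infty$ in (i) and (ii), one finds the melting rates of a
ball of ice in $\R^n$. These were discovered by Herrero and Vel\'azquez \cite{HV},
refined by Had\v zi\'c and Rapha\"el \cite{HR}, and established to leading order for all
radial solutions by Kriventsov and Weiss \cite{KW}. Nonsharp rates for the Stefan
problem without symmetry are due to Fioravanti, Ros-Oton and Torres-Latorre \cite{FRT}.

The logarithms in Theorem~\ref{thm:rates} come from the zero set that remains at time
$t_0$. The next result describes $u$, and is a statement about the obstacle problem
alone.

\begin{thm}[Second blowup]\label{thm:obstacle}
Let $u\ge0$ solve $\Delta u=f\chi_{\{u>0\}}$ near $0$, with $f=1+O(|x|)$, and let
$u=p_2+o(|x|^2)$ with $p_2$ as above. If $\ell=0$, then $u=p_2+O(|x|^{2+\gamma})$ for
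some $\gamma>0$. If $\ell\ge1$, set
\[
 m_*(r):=|\log r|^{-\frac2{n-2}}\quad(n\ge3),\qquad
 m_*(r):=|\log r|^{\frac12}e^{-2\sqrt{|\log r|}}\quad(n=2).
\]
Then $\sup_{B_r}|u-p_2|\asymp r^2m_*(r)$, and for some $A>0$
\[
 \frac{u(rx)-p_2(rx)}{r^2m_*(r)}\longrightarrow
 A\Bigl(\frac\ell n|x'|^2-|x_1|^2\Bigr)\qquad\hbox{in }L^1(B_1)\hbox{ as }r\downarrow0.
\]
\end{thm}

For $f\equiv1$, the points of positive rank are thus the anomalous points of Figalli and
Serra \cite{FS}. They showed that such points exist and that subsequential second
blowups are harmonic quadratic forms of a special block structure. A rate
$|\log r|^{-\epsilon_0}$, with a dimensional $\epsilon_0>0$, was proved by Colombo,
Spolaor and Velichkov \cite{CSV}, and again in \cite{FS}. That the cross sections of the
zero set are asymptotically ellipsoids is due to Eberle, Shahgholian and Weiss
\cite{ESW}; what we need is their size.

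\subsection{Main ideas}

At scale $r=e^{-s}$ the zero set is a thin tube around $V$. Away from it, $u-p_2$ is
close to a harmonic quadratic form, which equals $-x''\cdot M(s)x''$ on $V$, and $M$
determines the width of the tube. The pressure and the derivatives $\partial_eu$,
$e\in V$, are almost harmonic off the tube and vanish on it. Their leading modes, of
degrees $0$ and $1$, therefore decay in $s$ at rates given by the capacity of the cross
sections. Since the modes of degree $1$ are the columns of $-2M$, this closes a system
of differential equations. (A reduction to an ODE through potentials is also the method
of \cite{KW}.) When $n=2$ the capacity is only logarithmically small, and the system is
needed to second order.

On $V_1$, the ratio $\det M/(\tr M/\ell)^\ell$ turns out to be almost increasing, which
forces $M$ to become a multiple of the identity. This quantization parallels that of
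cylindrical mean curvature flows \cite{SX,DZ}, where derivatives in the degenerate
directions likewise decay fast \cite{Sz}. Once $M$ is known, we follow the pressure
down to the scale at which the zero sets at times $t_0-\tau$ and $t_0$ begin to differ,
and read off $r_\perp$ there.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} recalls what we use from \cite{CKM}. Section~\ref{sec:modes}
introduces the leading modes, and Section~\ref{sec:flux} derives their equations.
Theorems~\ref{thm:obstacle}, \ref{thm:rates} and \ref{thm:examples} are proved in
Sections~\ref{sec:quant}, \ref{sec:rates} and \ref{sec:examples}, respectively.

\section{Preliminaries}\label{sec:prelim}

We write $S$ for the unit sphere of $\R^d$, $S_V:=S\cap V$, $B'$ and $B''$ for balls in
$V^\perp$ and $V$, and $\Phi_n$ for the fundamental solution of $-\Delta$ in $\R^n$. Set
\[
 u_\tau:=w(\cdot,t_0-\tau),\qquad v_\tau:=\frac{u-u_\tau}\tau
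 =\frac1\tau\int_{t_0-\tau}^{t_0}p\,dt .
\]
We use the following results of \cite{CKM}, valid under (A1)--(A3).
\begin{enumerate}[label=(P\arabic*)]
\item (\S1.1, Rem.~4.6, Prop.~6.6.) Near $0$ one has $t_0-T(x)\le C|x|$ and
$\Delta u_\tau=f_\tau\chi_{\{u_\tau>0\}}$, where
$f_\tau=1-\int_{T\wedge(t_0-\tau)}^{t_0-\tau}c\,dt$. Hence $|f_\tau-1|\le C|x|$,
$0\le f_\tau-f_0\le C\tau$, and $u_\tau$ vanishes near $0$ if $\tau>0$.
\item (Lem.~3.4.) On bounded time intervals $p$ is bounded and has bounded support, and
$-\Delta p=c$ in $\Omega_t$. For a.e.\ $t<t'$, if $c(\cdot,t)\le Ac(\cdot,t')$ on
$\Omega_t$, then $p(\cdot,t)\le Ap(\cdot,t')$.
\item (Prop.~6.3, Lem.~B.1.) As $\tau\downarrow0$,
$r_\perp^{-2}u_\tau(r_\perp x)\to W(x')$ locally uniformly. Here
\[
 W=p_2+\Phi_n*\chi_E-(\Phi_n*\chi_E)(0)\ge0
\]
solves $\Delta W=\chi_{\{W>0\}}$ in $V^\perp$, and its zero set $E$ is a centered
ellipsoid with $\max_E|x'|=1$.
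\end{enumerate}
Such a $W$ exists for every $p_2$, by the classical theory of ellipsoidal potentials
(see e.g.\ \cite{EW}). It satisfies $W\ge C^{-1}\operatorname{dist}(\cdot,E)^2$.

By a {\it solution with source} $f\ge\frac12$ we mean a function $\bar u\ge0$ with
$\Delta\bar u=f\chi_{\{\bar u>0\}}$. By {\it nondegeneracy} \cite{Caf}, $\bar u$ vanishes
near $x$ if $\sup_{B_\lambda(x)}\bar u<\lambda^2/(4d)$. Any two solutions satisfy
\begin{equation}\label{kato}
 \Delta(\bar u_1-\bar u_2)\ge-|f_1-f_2|\qquad\hbox{in }\{\bar u_1>\bar u_2\}.
\end{equation}

\begin{lem}[Thin tubes]\label{lem:tube}
Let $A,a\ge0$. Let $F\le A$ be continuous on
$\overline{B'_\eta}\times\overline{B''_L(z)}$, with $F\le0$ for $|x'|=\eta$ and
$\Delta F\ge-a$ in $\{F>0\}$. Then $F(\cdot,z)\le a\eta^2+CAe^{-L/(C\eta)}$.
\end{lem}
\begin{proof}
Compare $F$ with
\[
 a(\eta^2-|x'|^2)+CAe^{-\sqrt{n/k}\,L/\eta}\prod_{i\le n}\cos\frac{x_i'}\eta
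 \ \sum_{i\le k}\cosh\frac{\sqrt n\,(x''_i-z_i)}\eta.\qedhere
\]
\end{proof}

\begin{lem}[Growth in cones]\label{lem:cone}
Let $\gamma>0$. If $F$ is continuous, positive and superharmonic in $\{u>0\}$ near $0$,
then $F\ge C^{-1}|x|^\gamma$ near $0$ on some open cone. If this is assumed only in
$\{u>0\}\cap\{x\cdot e>0\}$, then the same holds with $|x|^{1+\gamma}$.
\end{lem}
\begin{proof}
This is the type of barrier used in \cite[\S5]{CKM}. The set $S_V$ has zero capacity in
$S$. Hence the first Dirichlet eigenvalues of smooth domains exhausting
$S\setminus V$ tend to $0$, and for a hemisphere minus $V$ they tend to $d-1$. The cone
over one of these domains thus carries a positive harmonic function, vanishing on its
boundary, of homogeneity less than $\gamma$, respectively $1+\gamma$. Near $0$, the
closed cone minus its vertex lies in $\{u>0\}$. Apply the maximum principle.
\end{proof}

\begin{lem}\label{lem:v0}
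As $\tau\downarrow0$, $v_\tau$ converges boundedly in $L^1$ to a function $v_0\ge0$ with
$-\Delta v_0=c(\cdot,t_0)$ in $\{u>0\}$.
\end{lem}
\begin{proof}
By (P2) and (A1), $p(\cdot,t)\le p(\cdot,t')+o(1)$ for a.e.\ $t<t'<t_0$, as
$t\uparrow t_0$. So $\int p(\cdot,t)$ has an essential limit, and therefore
$p(\cdot,t)$ has one in $L^1$. The equation passes to the limit because
$\Omega_{t_0}=\bigcup_{t<t_0}\Omega_t$.
\end{proof}

\section{Leading modes and the rank}\label{sec:modes}

Except where $v_\tau$ appears, Sections~\ref{sec:modes}--\ref{sec:quant} use only the
hypotheses of Theorem~\ref{thm:obstacle}.

\subsection{Three families of functions}

Throughout, $r=e^{-s}$, a prime on a function of $s$ denotes $d/ds$, and
$u^s(x):=r^{-2}u(rx)$. Fix $\sigma:=1/(100d)$ and a large $s_0$, and set
\[
 \e(s):=e^{-\sigma s}+\sup_{s'\ge s_0-3}e^{-\sigma|s-s'|}\|u^{s'}-p_2\|_{L^\infty(B_1)}.
\]
Then $\e$ is small, tends to $0$, and $\log\e$ is $\sigma$-Lipschitz. We use the
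following functions of $s$:
\[
\begin{array}{llll}
 \delta:=\e^{(n-2)/2},& L:=\e^{1/8},& \vt:=\e^{1/8}&\hbox{if }n\ge3,\\[2pt]
 \delta:=1/\log(1/\e),\quad& L:=\delta^3,\quad& \vt:=\delta\log(1/\delta)\quad&\hbox{if }n=2,
\end{array}
\]
and $\eta:=L^2$. Here $\delta$ bounds the capacity of a cross section of the zero set,
$\eta$ and $L$ are the width and length of the tubes in which we work, and $\vt$ is a
relative error. Note that $\sqrt\e/\eta\le L\le\vt$ and $\delta\le\vt$. Since
$r^{1/4}\le\e^{20d}e^{-\sigma s}$, errors of size $r^{1/4}L^{-2}$ are absorbed by the
other error terms below, and we call them {\it negligible}.

We consider three kinds of functions $\phi$. Each has a degree $j$, an interval $I$ of
scales, rescalings $\phi_s(x):=r^{-j}\phi(rx)$, and approximations $\tilde\phi_s$.
\begin{itemize}
\item $\phi=u-p_2$, with $j=2$, $I=[s_0,\infty)$ and $\tilde\phi_s=\phi_s$.
\item $\phi=\partial_eu$ for $e\in S_V$, with $j=1$, $I=[s_0,\infty)$ and
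$\tilde\phi_s=r^{-1/2}(u^s(\cdot+r^{1/2}e)-u^s)$.
\item $\phi=v_\tau$ for small $\tau$, with $j=0$, $I=[s_0,s_*]$ and
$\tilde\phi_s=\phi_s$. Here $s_*=s_*(\tau)$ is the first $s\ge s_0$ at which
\begin{equation}\label{sstar}
 \tau e^{2s}\sup_{B_{8r}}v_\tau=\vt\e .
\end{equation}
\end{itemize}
The scale $s_*$ is finite because $\tau v_\tau=u$ near $0$, and $s_*\to\infty$ as
$\tau\to0$ because $v_\tau$ is bounded. All constants below are independent of $s$, $e$
and $\tau$.

In each case $\tilde\phi_s$ is a multiple of the difference of two solutions, with
sources $1+O(r)$, which are within $C\e$ of $p_2$ in $B_8$. Their zero sets thus lie in
$\{|x'|\le C\sqrt\e\}$. For $j\le1$, both solutions are within $\vt\e$ of $u^s$. Using
\eqref{kato}, (P1), and the uniform $C^{1,1/2}$ bound for $u^s$, we have in $B_8$
\begin{equation}\label{field}
\begin{gathered}
 |\phi_s|\le C,\qquad|\phi_s-\tilde\phi_s|\le Cr^{1/4},\qquad
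 \Delta(\tilde\phi_s)_\pm\ge-Cr^{1/4},\\
 |\Delta\tilde\phi_s|\le Cr^{1/4}\quad\hbox{where both solutions are positive}.
\end{gathered}
\end{equation}
We measure the size of $\phi$ by
\[
 N(s):=e^{-\sigma s}+\sup_{s'\in[s_0-3,s_0]\cup I}e^{-\sigma|s-s'|}
 \|\phi_{s'}\|_{L^\infty(B_1)}.
\]
Thus $|\phi_s|\le CN$ in $B_8$, and $N=\e$ when $j=2$.

Fix $0\le\zeta\in C_c^\infty(-\frac14,\frac14)$ with integral $1$. For a function
$\Theta$ on $S$, let
\[
 \br{\phi,\Theta}(s):=\int\zeta(\lambda)\fint_Se^{j\lambda}\phi_s(e^{-\lambda}\theta)
 \Theta(\theta)\,d\theta\,d\lambda .
\]
With $D:=d-2+2j$ and $\mathcal L:=\Delta_S+j(j+d-2)$, polar coordinates give
\begin{equation}\label{polar}
 (\partial_s^2-D\partial_s)\br{\phi,\Theta}+\br{\phi,\mathcal L\Theta}
 =\br{|x|^2\Delta\phi,\Theta},
\end{equation}
where the same $j$ is used on both sides. The {\it leading mode} of $\phi$ is the
homogeneous harmonic polynomial $b=b_s$ of degree $j$ defined by the first of the
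identities
\begin{equation}\label{bdef}
 \fint_SbY=(1-D^{-1}\partial_s)\br{\phi,Y},\qquad
 \fint_Sb'Y=-D^{-1}\br{|x|^2\Delta\phi,Y},
\end{equation}
for all spherical harmonics $Y$ of degree $j$. The second follows from \eqref{polar}.

Part (iii) of the next lemma is a dichotomy between neutral and decaying modes, in the
spirit of \cite{MZ}.

\begin{lem}[Approximation by the leading mode]\label{lem:mode}
For $s\in I$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\|\phi_s-b\|_{L^{d/(d-1)}(B_2)}\le C\delta N$, and $|\phi_s-b|\le C\vt N$ in
$B_2\cap\{|x'|\ge\eta/4\}$.
\item For fixed $\Theta\in L^d(S)$, the difference $\br{\phi,\Theta}-\fint_Sb\Theta$ and
the first two derivatives of $\br{\phi,\Theta}$ are $O(\delta N)$. In particular
$|b'|\le C\delta N$.
\item $N\le C|b|+Ce^{-\sigma s}$. There is $\bar s$ such that, if
$|b_{s_1}|>e^{-\sigma s_1}$ for some $s_1\ge\bar s$, then $N\le C|b|$ and
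$|b'|\le C\delta|b|$ for all $s\ge s_1$ in $I$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{field}, $|\Delta\tilde\phi_s|\le\Delta|\tilde\phi_s|+Cr^{1/4}$ as measures.
Test this with the capacitary potential of $B'_{C\sqrt\e}$ in $B'_\lambda$, times a
cutoff in $x''$ at scale $\lambda$. The Laplacian of this test function has mass at most
$C\delta\lambda^k$, so
\begin{equation}\label{mass}
 \int_{B_\lambda(z)}|\Delta\tilde\phi_s|\le C\delta N\lambda^k
 \qquad(z\in V\cap B_5,\ \eta\le\lambda\le1).
\end{equation}
The function $H_s:=\tilde\phi_s+\Phi_d*(\chi_{B_4}\Delta\tilde\phi_s)$ is harmonic in
$B_4$, and $\|\phi_s-H_s\|_{L^{d/(d-1)}(B_4)}\le C\delta N$. On
$B_2\cap\{|x'|\ge\eta/4\}$, summing \eqref{mass} over dyadic $\lambda\in[\eta,1]$ gives
$|\phi_s-H_s|\le C\delta N\sum\lambda^{2-n}\le C\vt N$.

Let $h_s(x):=r^jH_s(x/r)$. Then $h_s-h_{s-1}$ is harmonic and $O(r^j\delta N)$ in
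$B_{3r}$. Telescoping towards $s_0$, the terms of degree greater than $j$ in the
expansion of $H_s$ add up to at most $Cr+C\sum_{i\ge0}e^{-i}(\delta N)(s-i)$ in $B_2$.
If $j\ge1$, the Taylor coefficients of $h_s$ of degree less than $j$ tend to $0$ as
$s\to\infty$. Telescoping towards $\infty$, the corresponding terms of $H_s$ are at most
$C\sum_{i\ge1}e^{-i}(\delta N)(s+i)$. Both bounds are $O(\delta N)$, because
$\log(\delta N)$ is $d\sigma$-Lipschitz.

So (i) holds with the degree $j$ part of $H_s$ in place of $b$. Derivatives in $s$ of
$\br{\phi,\Theta}$ fall on $\zeta$, and vanish on homogeneous functions of degree $j$.
Hence $b$ differs from that part of $H_s$ by $O(\delta N)$, and (i) and (ii) follow.

For (iii), let $g(s):=\|\phi_s\|_{L^\infty(B_1)}$. By (i) and the mean value inequality
for $|\tilde\phi_s|$,
\begin{equation}\label{gb}
 g\le C|b|+C\delta N,\qquad|b|\le Cg+C\delta N .
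\end{equation}
Suppose that $N(s)>C_0e^{-\sigma s}$, and let $s'$ attain the supremum in $N(s)$. Since
$g$ is bounded, $s$ and $s'$ are as large as we wish if $C_0$ is large. By maximality,
$N(s')\le2g(s')$. Fix $K$, and let $s''\in I$ with $|s''-s'|\le K$. If $C_0$ is large
depending on $K$, then \eqref{gb} and $|b'|\le C\delta N$ give
$\min(g(s''),|b_{s''}|)\ge c_1g(s')$, with $c_1>0$ independent of $K$. Choose $K$ with
$e^{-\sigma K}<c_1$. If $|s-s'|\ge K$, the point $s''$ between $s'$ and $s$ at distance
$K$ from $s'$ contradicts maximality. So we may take $s''=s$, which gives
$N(s)\le C|b_s|$. This proves the first claim.

Consequently $|b'|\le C\delta|b|$ as long as $|b|>e^{-\sigma s}$. This condition persists
once $C\delta<\sigma$, which proves the second claim.
\end{proof}

\subsection{The matrix $M$}

Let $Q$ be the leading mode of $u-p_2$. Let $b^e\in\R^d$ be that of $\partial_eu$,
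identified with its gradient and extended linearly to $e\in V$. It has the form
$b^e=\int(\partial_eu^s)\,x\,F(|x|)\,dx$ with a fixed $F\in C_c^\infty(0,2)$.
Integration by parts and Lemma~\ref{lem:mode}(i) give, for $e,e'\in S_V$,
\begin{equation}\label{sym}
 e'\cdot b^e=e\cdot b^{e'},\qquad b^e=\nabla\partial_eQ+O(\delta\e).
\end{equation}
By Lemma~\ref{lem:mode}(iii), for each $e$ either $N=O(e^{-\sigma s})$, or
$|b^e|\ge e^{-o(s)}$. The first alternative holds exactly when $e\in V_0$. The condition
$|b^e_{s_1}|>e^{-\sigma s_1}$ is open in $e$, so by compactness, for large $s$,
\begin{equation}\label{V01}
 \begin{aligned}
 &|b^e|\le CN\le Ce^{-\sigma s}&&\hbox{for all unit }e\in V_0,\\
 &|b^e|\ge e^{-o(s)},\quad N\le C|b^e|&&\hbox{uniformly for unit }e\in V_1.
 \end{aligned}
\end{equation}
Define a symmetric operator $M=M(s)$ on $V$, vanishing on $V_0$, by
$e'\cdot Me:=-\frac12e'\cdot b^e$ for $e,e'\in V_1$. If $\ell\ge1$, set
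\[
 m:=\tr M/\ell,\qquad \mu(\theta):=\theta\cdot M\theta/m\quad(\theta\in S_V).
\]

\begin{lem}\label{lem:M}
If $\ell=0$, then $\e\asymp e^{-\sigma s}$. If $\ell\ge1$, then for large $s$ we have
$m\asymp\e=e^{-o(s)}$, $|M|\le Cm$, and
\begin{equation}\label{Qform}
 Q=\frac{\ell m}n|x'|^2-x''\cdot Mx''+O(\vt\e),\qquad b^e=-2Me+O(\vt\e).
\end{equation}
\end{lem}
\begin{proof}
Let $Z:=\{u=0\}$. Since $Q\to0$, \eqref{bdef} gives
\[
 \fint_SQY=-\frac1{d+2}\int_s^\infty\br{|x|^2\chi_Z,Y}+O(r).
\]
Put $G(s):=\int_s^\infty\br{|x|^2\chi_Z,1}$. The harmonic $Y=|x''|^2-\frac kn|x'|^2$ is
at least $\frac12$ in the directions of $Z$, and $\fint_SQY$ is a positive multiple of
$\Delta_{x''}Q$. Hence $G\le-C\Delta_{x''}Q+Cr$ and $|Q|\le CG+Cr$. With
Lemma~\ref{lem:mode}(iii), this shows that $\e$ is comparable to the nonincreasing
function $G+e^{-\sigma s}$. By \eqref{sym} and \eqref{V01},
\[
 Q(0,x'')=-x''\cdot Mx''+O(\delta\e+e^{-\sigma s}),\qquad\hbox{so}\qquad
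 \e\le C\tr M+Ce^{-\sigma s}.
\]
This settles the case $\ell=0$. If $\ell\ge1$, then $\e\ge e^{-o(s)}$ by \eqref{sym} and
\eqref{V01}, so $\e\asymp m$. Finally, a harmonic $Y$ which vanishes on $V$ is
$O(\sqrt\e)$ in the directions of $Z$, so $\fint_SQY=O(\e^{3/2})$. This gives
\eqref{Qform}.
\end{proof}

\section{Cross sections and the equations for the modes}\label{sec:flux}

From now on $s$ is large.

\subsection{Cross sections of the zero set}

Let $\kappa:=(\Phi_n*\chi_E)(0)$ if $n\ge3$, and $\kappa:=|E|/(4\pi\delta)$ if $n=2$. For
$y>0$ put
\[
 E(y):=\sqrt{y/\kappa}\,E,\qquad W^y(x):=\frac y\kappa\,W\bigl(\sqrt{\kappa/y}\,x'\bigr),
\]
and put $E(y):=\emptyset$ for $y\le0$. The formula for $W$ gives
\begin{equation}\label{Wy}
 p_2-W^y=y(1+O(\vt))\quad\hbox{on }\{|x'|=\eta\},\qquad\hbox{if }\vt^2\e\le y\le C\e.
\end{equation}

\begin{lem}[Cross sections]\label{lem:slice}
Let $\bar u$ be a solution in $B_4$ with source $1+O(r)$ and $|\bar u-p_2|\le C\e$. Let
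$z\in V$, $|z|\le\frac32$, and $\max(\vt^2\e,\vt|y|)\le\lambda\le C\vt\e$. If
\[
 |\bar u-p_2+y|\le\lambda\qquad\hbox{on }\partial B'_\eta\times B''_{4L}(z),
\]
then $E(y-C\lambda)\subset\{\bar u(\cdot,x'')=0\}\subset E(y+C\lambda)$ for
$|x''-z|\le2L$.
\end{lem}
\begin{proof}
Let $K$ be a large constant. By \eqref{kato} and Lemma~\ref{lem:tube}, an inequality
between $\bar u$ and a solution with source $1$ that holds on the lateral boundary
persists, up to an error $\e^9$, on $B'_\eta\times B''_{3L}(z)$. Note also that changing
a positive $y=O(\e)$ by $\lambda$ moves $\partial E(y)$ by more than $\e$.

If $y-K\lambda\ge\lambda$, then \eqref{Wy} gives $\bar u\le W^{y-K\lambda}+\e^9$. By
nondegeneracy, $\bar u$ vanishes on $E(y-2K\lambda)$. Otherwise that set is empty.

If $y\ge-2\lambda$, then $\bar u\ge W^{y+K\lambda}-\e^9$, which is positive outside
$E(y+2K\lambda)$. If $y<-2\lambda$, then $\bar u\ge p_2+\lambda-\e^9>0$.
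\end{proof}

For the rest of this section let $\ell\ge1$ and $j\in\{0,1\}$. Let $z=|z|\theta\in V$
with $\frac12\le|z|\le\frac32$. By Lemma~\ref{lem:mode}(i) and \eqref{Qform},
Lemma~\ref{lem:slice} applies with $y=z\cdot Mz$ and $\lambda=C\vt\e$ to both solutions
$\bar u$ that define $\tilde\phi_s$. With $h:=C\vt$ we obtain
\begin{equation}\label{sandwich}
 E_-\subset\{\bar u(\cdot,x'')=0\}\subset E_+\quad\hbox{for }|x''-z|\le2L,\qquad
 E_\pm:=E\bigl(m|z|^2(\mu(\theta)\pm h)\bigr).
\end{equation}

\subsection{The flux into the zero set}

Let $\varphi_\pm$ be the capacitary potential of $E_\pm$ in $B'_{\eta|z|}$, and let
$\cc_\pm$ be the corresponding capacity. Both are zero if $E_\pm$ is empty. Then
$\Delta\varphi_\pm=\cc_\pm(\omega_\pm^{\rm out}-\omega_\pm^{\rm in})$, with probability
measures on $\partial B'_{\eta|z|}$ and $\partial E_\pm$. Since $\varphi_\pm$ is a Green
potential in the ball and $E_\pm\subset B'_{CL\eta}$, the measure
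$\omega^{\rm out}_\pm$ is uniform up to a factor $1+O(L)$, and
$\int\varphi_\pm\le C\cc_\pm\eta^2$. Moreover,
\begin{equation}\label{cap}
 \cc_\pm=|z|^{n-2}\cc_0J_\pm(1+O(L)),\qquad J_\pm:=J(\mu(\theta)\pm h),\qquad
 \cc_0\asymp\delta,
\end{equation}
where $J(x):=0$ for $x\le0$ and, for $x>0$,
\[
\begin{array}{lll}
 \cc_0:=\capa(E)(m/\kappa)^{\frac n2-1},\quad&J(x):=x^{\frac n2-1}&\hbox{if }n\ge3,\\[4pt]
 \cc_0:=\dfrac{4\pi}{\Lambda+\log\eta^2},&
 J(x):=\Bigl(1-\dfrac{\log x}{\Lambda+\log\eta^2}\Bigr)^{-1}\quad&\hbox{if }n=2.
\end{array}
\]
Here $\capa(E)$ is the Newtonian capacity if $n\ge3$ and the logarithmic capacity if
$n=2$, and in the latter case
\[
 \Lambda:=\log\frac{\kappa}{\capa(E)^2m}=\frac{1+O(\vt)}\delta .
\]
The function $J$ is nondecreasing on the bounded range where we use it.

Let $\varrho_L$ be a standard mollifier supported in $B''_L$, and let $\varphi_0$ be a
fixed cutoff in $B_1'$, equal to $1$ near $0$. Define the flux and the lateral mean
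\[
 \nu(z):=\int\phi_s\,\Delta\bigl(\varphi_0(x')\varrho_L(x''-z)\bigr)dx,\qquad
 a(z):=\int\varrho_L(x''-z)\fint_{|x'|=\eta|z|}\phi_s\ dx''.
\]
Both are linear in $\phi$, and $a(z)=b(z)+O(\vt N)$ by Lemma~\ref{lem:mode}(i).

\begin{lem}[Flux]\label{lem:flux}
For some $\lambda=\lambda(z)\in[0,1]$,
\[
 \nu(z)=\cc_+a(z)-(\cc_+-\cc_-)\bigl(\lambda b(z)+O(\vt N)\bigr)+O(\delta LN).
\]
\end{lem}
\begin{proof}
Off $E_+$ the Laplacian of $\tilde\phi_s$ is negligible. So, up to a negligible error, we
may replace $\phi_s$ by $\tilde\phi_s$ and then $\varphi_0$ by $\varphi_+$ in $\nu(z)$.
The term containing $\Delta\varrho_L$ is $O(\delta N\eta^2L^{-2})$. Hence
$\nu=\cc_+(a-a^{\rm in})+O(\delta LN)$, where $a^{\rm in}$ is the mean of $\tilde\phi_s$
for the measure $\omega_+^{\rm in}\otimes\varrho_L(\cdot-z)$.

Let $A_\pm:=(\pm b(z)+C\vt N)_+$. Since $\tilde\phi_s=0$ on $E_-\times B''_{2L}(z)$,
Lemma~\ref{lem:tube} gives $\pm\tilde\phi_s\le A_\pm(1-\varphi_-)+\e N$ on
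$B'_{\eta|z|}\times B''_L(z)$. By the symmetry of the Green function,
\[
 \cc_+\int\varphi_-\,d\omega_+^{\rm in}=\cc_-\int\varphi_+\,d\omega_-^{\rm in}=\cc_-.
\]
Therefore $\pm\cc_+a^{\rm in}\le(\cc_+-\cc_-)A_\pm+C\delta\e N$, which proves the claim.
\end{proof}

\subsection{The equations for the modes}

For $F$ on $S_V$, let $\Pi_0F:=\fint_{S_V}F$ and $\Pi_1F:=k\fint_{S_V}F\theta$. Let
$\psi$ be the digamma function, $\gamma_j:=\psi(1)-\psi(j+k/2)$, and let $\varpi$ be the
area of $S_V$ divided by that of $S$. Set
\[
\begin{array}{llll}
 \alpha_0:=\dfrac{\varpi\cc_0}{d-2},\quad\alpha_1:=\dfrac{\varpi\cc_0}k,\quad&
 \vt_*:=\vt,&\cB:=\emptyset&\hbox{if }n\ge3,\\[8pt]
 \alpha_j:=\dfrac2{\Lambda+\gamma_j},&\vt_*:=\vt^2,\quad&\cB:=\{\mu\le2h\}\quad&\hbox{if }n=2.
\end{array}
\]

\begin{prop}[Mode equation]\label{prop:ode}
There are $\hat b=b+O(\delta^2N)$, locally Lipschitz in $s$, and a function $\cN$ on
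$S_V$, both linear in $\phi$, such that
\[
 \hat b'=-\alpha_j\Pi_j\cN+O(\delta\vt_*N),\qquad
 \cN(\theta)=\tilde J(\theta)\,b(\theta)+O\bigl((\vt_*+\vt\chi_\cB(\theta))N\bigr),
\]
where $J_-\le\tilde J\le J_+$. The function $\tilde J$ may depend on $\phi$.
\end{prop}
\begin{proof}
Let $\bar\nu(\theta)$ and $\bar a(\theta)$ be the averages of $|z|^{2-n-j}\nu(z)$ and
$|z|^{-j}a(z)$ over $z=e^{-\lambda}\theta$, with weight $\zeta(\lambda)d\lambda$. In the
second identity of \eqref{bdef}, $\Delta\phi_s$ is tested against a fixed smooth
function. On $\{|x'|\le C\sqrt\e\}$ this function differs by $O(L)$ from the
mollification of its restriction to $V$. By \eqref{mass},
\begin{equation}\label{first}
 D\fint_Sb'Y=-\varpi\fint_{S_V}\bar\nu Y+O(\delta LN).
\end{equation}
If $n\ge3$, take $\hat b:=b$ and $\cN:=\bar\nu/\cc_0$, and use Lemma~\ref{lem:flux} and
\eqref{cap}.

Now let $n=2$. Then $D=k+2j$ and $\varpi=k/(2\pi)$, so \eqref{first} reads
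\begin{equation}\label{first2}
 -2\pi b'=\Pi_j\bar\nu+O(\delta LN).
\end{equation}
Set $\cN:=\bar\nu/\cc_0-\bar a+b$. By Lemma~\ref{lem:flux},
\[
 \cN=\tilde Jb+O\bigl(\vt N(|J_+-1|+|J_--1|)+LN\bigr).
\]
Since $J_\pm=1+O(\vt)$ off $\cB$, this has the stated form. It remains to compute
$\Pi_j\bar a$ to higher order.

Let $\xi:=|\theta'|^2$ on $S$. Let $Y=1$ if $j=0$, and let $Y$ be linear in $x''$ if
$j=1$. We apply \eqref{polar} to $\Theta:=Y\log\max(\xi,\eta^2)$, with $\eta$ frozen at
its current value. Off $V$ we have $\Delta_S\log\xi=-2k$ and
$\nabla_SY\cdot\nabla_S\log\xi=-2jY$. Hence, relative to the normalized measure on $S$,
\[
 \mathcal L\Theta=-2DY\chi_{\{\xi>\eta^2\}}+2k(1-\eta^2)^{k/2}\,Y\omega_\eta,
\]
where $\omega_\eta$ is the uniform probability measure on $\{\xi=\eta^2\}$. Since
$|\nabla\tilde\phi_s|\le CN/\eta$ where $|x'|\asymp\eta$, changing $|x'|$ there by a
factor $1+O(L)$ changes $\tilde\phi_s$ by $O(LN)$. Therefore
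\[
 \br{\phi,\mathcal L\Theta}=-2D\br{\phi,Y}+2k\fint_{S_V}\bar aY+O(LN).
\]
In the first term of \eqref{polar} we may replace $\Theta$ by $Y\log\xi$, with error
$O(\eta^2N)$. On the zero sets $\Theta=Y\log\eta^2$, so by \eqref{bdef} the right side of
\eqref{polar} is $-D\log\eta^2\fint_Sb'Y$, up to a negligible error.

Under the weight $Y^2$, the variable $\xi$ has the law ${\rm Beta}(1,D/2)$. Thus
$\fint_SbY\log\xi=c_j\fint_SbY$, with $c_j:=\psi(1)-\psi(1+D/2)=\gamma_j-2/D$. Put
\[
 R_Y:=\partial_s\br{\phi,Y\log\xi}-D\Bigl(\br{\phi,Y\log\xi}-c_j\fint_SbY\Bigr)
 -2\Bigl(\br{\phi,Y}-\fint_SbY\Bigr).
\]
By Lemma~\ref{lem:mode}(ii), $R_Y$ and $R_Y'$ are $O(\delta N)$. Using
$D\br{\phi,Y}=D\fint_SbY+\partial_s\br{\phi,Y}$, identity \eqref{polar} becomes
\[
 2k\fint_{S_V}\bar aY=2D\fint_SbY+D(\gamma_j-\log\eta^2)\fint_Sb'Y-R_Y'+O(LN).
\]
We have $D\fint_SbY=k\fint_{S_V}bY$. Define $R$, a number if $j=0$ and a vector in $V$
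if $j=1$, by $2k\fint_{S_V}RY=-R_Y$. Then
\[
 \Pi_j(\bar a-b)=\tfrac12(\gamma_j-\log\eta^2)\Pi_jb'+R'+O(LN).
\]
Insert this and $\bar\nu=\cc_0(\cN+\bar a-b)$ into \eqref{first2}. The terms
$\log\eta^2$ cancel, and we get
\[
 -\tfrac12(\Lambda+\gamma_j)\,b'=\Pi_j\cN+R'+O(LN).
\]
Since $\alpha_j=2\delta+O(\delta\vt)$ and $|\delta'|\le\delta^2$, the claim follows with
$\hat b:=b+2\delta R$.
\end{proof}

\section{Quantization of the second blowup}\label{sec:quant}

In this section $\ell\ge1$. Unmarked averages are over $S_V$, and $|\cdot|$ denotes
normalized measure on $S_V$. The exponent $\beta\in(0,\frac12)$ may decrease from line
to line.

\begin{prop}\label{prop:quant}
We have $\delta\asymp s^{-1}$ if $n\ge3$, and $\delta\asymp s^{-1/2}$ if $n=2$. Moreover,
\[
 \mu(\theta)=|\theta_1|^2(1+O(s^{-\beta}))\qquad\hbox{uniformly on }S_V.
\]
\end{prop}
\begin{proof}
We apply Proposition~\ref{prop:ode} to $\partial_eu$, and write $\hat b^e$ and $\cN^e$.
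For unit $e$ we have $N\le Cm$, by \eqref{sym} and Lemma~\ref{lem:mode}(iii). Put
$\mathsf e:=\delta(\vt_*+\vt|\cB|)$.

\textbf{\emph{The trace.}}
For an orthonormal basis $e_1,\dots,e_k$ of $V$, let
\[
 \hat m:=-\frac1{2\ell}\sum_ie_i\cdot\hat b^{e_i}=m(1+O(\delta^2)).
\]
By linearity, $\sum_i(\theta\cdot e_i)\cN^{e_i}(\theta)=\cN^\theta(\theta)$. Also
$b^\theta\cdot\theta=-2m\mu(\theta)+O(e^{-\sigma s})$, and
$(J_+-J_-)|\mu|\le C(\vt_*+\vt\chi_\cB)$ by the definition of $J$. Hence
\begin{equation}\label{trace}
 \ell(\log\hat m)'=-k\alpha_1\fint J_+\mu+O(\mathsf e).
\end{equation}
The form $\mu$ is bounded and has mean $\ell/k$, so
$\fint J_+\mu=\fint\mu_+^{n/2}+o(1)\asymp1$. Thus $-(\log\hat m)'\asymp\delta$. Since
$\hat m\asymp\e$, integration gives the stated size of $\delta$. In particular,
$\vt=O(s^{-\beta})$ and $\delta\vt_*=O(s^{-1-\beta})$.

\textbf{\emph{The determinant.}}
By \eqref{V01}, the map $V_1\ni e\mapsto\hat b^e\in\R^d$ is injective. Let $\mathcal V$
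be its $\ell$-dimensional Jacobian. Given $s$, choose $f_1,\dots,f_\ell\in V_1$ such that
the vectors $\hat b^{f_i}$ are orthonormal at $s$. Then
$(\log\mathcal V)'=\sum_i\hat b^{f_i}\cdot(\hat b^{f_i})'$. By \eqref{V01}, the errors in
Proposition~\ref{prop:ode} are relative to $|\hat b^{f_i}|=1$. By \eqref{sym} and
\eqref{V01}, the components of $\hat b^{f_i}$ in $V_0$ are $O(\delta^2)$. So Bessel's
inequality gives $\sum_i(\hat b^{f_i}\cdot\theta)^2\le|\theta_1|^2+C\delta^2$ on $S_V$,
and
\[
 (\log\mathcal V)'\ge-k\alpha_1\fint J_+|\theta_1|^2-C\mathsf e .
\]
Let $\cE:=\log(\mathcal V/(2\hat m)^\ell)$. The average of $\mu$ over the orthogonal
group of $V_1$ is $|\theta_1|^2$. Combining this with \eqref{trace}, we obtain
\begin{equation}\label{Eprime}
 \cE'\ge k\alpha_1\cI-C\mathsf e,\qquad
 \cI:=\fint\bigl(J(\mu+h)-J(|\theta_1|^2+h)\bigr)\bigl(\mu-|\theta_1|^2\bigr).
\end{equation}

\textbf{\emph{Coercivity.}}
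The integrand of $\cI$ is nonnegative. Let $\bar M:=m^{-1}M|_{V_1}$ and
$X:=|\bar M-\mathrm{Id}|$. Where $|\theta_1|^2\ge\frac12$, the difference quotient of $J$
that appears in $\cI$ is at least $C^{-1}$ if $n\ge3$, and at least $C^{-1}\delta$ if
$n=2$. In both cases $\alpha_1\cI\ge X^2/(Cs)$.

If $n=2$ we must also absorb $\delta\vt|\cB|$. The Remez inequality for the quadratic
form $\mu$ gives $|\{|\mu|\le2h\}|\le Ch^{1/2}$. On $\cB_-:=\{\mu\le-h\}$, the integrand
of $\cI$ is at least $\frac12|\theta_1|^2$. Since
$|\{|\theta_1|\le\lambda\}|\le C\lambda$, it follows that $|\cB_-|^3\le C\cI$. By Young's
inequality,
\[
 C\delta\vt|\cB|\le\tfrac12k\alpha_1\cI+C\delta\vt^{3/2},\qquad
 \delta\vt^{3/2}=O(s^{-1-\beta}).
\]
So for every $n\ge2$, \eqref{Eprime} yields
\begin{equation}\label{Eode}
 \cE'\ge\frac{X^2}{Cs}-Cs^{-1-\beta}.
\end{equation}

\textbf{\emph{Conclusion.}}
By \eqref{Qform}, $e^\cE=|\det\bar M|+O(s^{-\beta})$, so $\cE$ is bounded above. By
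\eqref{Eode}, $\cE$ has a finite limit and $\int X^2ds/s<\infty$. Hence $\liminf X=0$, and
the limit of $\cE$ is $0$. Since $\tr\bar M=\ell$, we have $-\log\det\bar M\asymp X^2$ when
$X$ is small. As $X$ is continuous, it follows that $X\to0$. Now \eqref{Eode} gives
$\cE'\ge-\cE/(Cs)-Cs^{-1-\beta}$. After decreasing $\beta$, we conclude that
$-\cE\le Cs^{-\beta}$, and hence $X^2\le Cs^{-\beta}$.
\end{proof}

In particular $|\cB|\le Ch^{1/2}$, so $\mathsf e=O(s^{-1-\beta})$. We will use the formula
\begin{equation}\label{moments}
 \fint|\theta_1|^{2a}=\frac{\Gamma(\ell/2+a)\,\Gamma(k/2)}{\Gamma(\ell/2)\,\Gamma(k/2+a)}
\end{equation}
and its derivative in $a$.

\begin{proof}[Proof of Theorem~\ref{thm:obstacle}]
The case $\ell=0$ is contained in Lemma~\ref{lem:M}. For $\ell\ge1$, by
Lemma~\ref{lem:mode}(i), Lemma~\ref{lem:M} and Proposition~\ref{prop:quant}, it suffices
to show that $\hat m\sim Am_*(e^{-s})$.

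Let $n\ge3$. Then $\alpha_1$ is a constant multiple of $m^{n/2-1}$, so \eqref{trace}
gives $(\hat m^{1-n/2})'=A_1+O(s^{-\beta})$ with $A_1>0$. This proves the claim, and also
that
\begin{equation}\label{alpha3}
 \frac k\ell\,\alpha_1\fint|\theta_1|^n=\frac2{(n-2)s}+O(s^{-1-\beta}).
\end{equation}

Let $n=2$. Where $|\theta_1|\ge h^{1/4}$ we have
\begin{equation}\label{Jexp}
 J_\pm=1+\Lambda^{-1}\log|\theta_1|^2+O(\delta s^{-\beta}).
\end{equation}
The complementary set has measure $O(h^{1/4})$, and $J_+=1+O(\vt)$ on it. By
\eqref{moments},
\[
 \frac k\ell\fint J_+\mu=1+\frac{\psi(1+\ell/2)-\psi(1+k/2)}\Lambda+O(\delta s^{-\beta}).
\]
So \eqref{trace} shows that $\lambda:=\log(1/\hat m)$ satisfies
\[
 \lambda'=\frac2{\Lambda_1}+O(s^{-1-\beta}),\qquad
 \Lambda_1:=\Lambda+\psi(1)-\psi(1+\ell/2).
\]
By the definitions of $\Lambda$ and $\kappa$, we have $\Lambda_1=\Lambda_2+O(\delta)$,
where $\Lambda_2:=\lambda+\log\lambda+\mathrm{const}$. Since
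$\Lambda_2'=(1+1/\lambda)\lambda'$, we get
$(\Lambda_2-1)\Lambda_2'=2+O(s^{-1/2-\beta})$. Therefore
\begin{equation}\label{Lambda}
 \Lambda_1=2\sqrt s+1+O(s^{-\beta}).
\end{equation}
Hence $\lambda'=s^{-1/2}-\frac1{2s}+O(s^{-1-\beta})$, and
$\hat m\sim As^{1/2}e^{-2\sqrt s}$.
\end{proof}

\section{Decay of the pressure and closing rates}\label{sec:rates}

Let $P=P_\tau(s)\in\R$ be the leading mode of $v_\tau$. Define
\[
 P_*(s):=s^{-\frac{2\ell}{(n-2)(n+\ell-2)}}\quad(n\ge3),\qquad
 P_*(s):=s^{\frac12+\frac1\ell}e^{-2\sqrt s}\quad(n=2,\ \ell\ge1).
\]

\begin{prop}[Decay of the pressure]\label{prop:pressure}
There is $s_1$ such that, for small $\tau$, we have $N\le CP$ on $[s_1,s_*]$. If $n=2$ and
$\ell=0$, then $s_*^{-C}\le P_\tau(s_*)\le C$. In all other cases,
$P_\tau(s_*)/P_*(s_*)$ has a positive finite limit as $\tau\downarrow0$.
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:cone} and \ref{lem:v0},
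$\liminf_{\tau\to0}N(s_1)\ge C^{-1}e^{-\sigma s_1/2}$ for all large $s_1$. Fix a large
$s_1$. For small $\tau$, Lemma~\ref{lem:mode}(iii) then gives $N\le C|P|$ and
$|P'|\le C\delta|P|$ on $[s_1,s_*]$. Also $P>0$, by Lemma~\ref{lem:mode}(i) and because
$v_\tau\ge0$.

If $n=2$ and $\ell=0$, then $\delta\asymp1/s$. This gives the lower bound, and the upper
bound holds because $v_\tau$ is bounded.

In the other cases we claim that, uniformly in $\tau$,
\begin{equation}\label{Pode}
 \bigl(\log(\hat P/P_*)\bigr)'=O(s^{-1-\beta})\qquad\hbox{on }[s_1,s_*],
\end{equation}
where $\hat P$ is given by Proposition~\ref{prop:ode} if $\ell\ge1$, and $\hat P:=P$ if
$\ell=0$. This suffices. Indeed, for each fixed $s_2\ge s_1$, Lemma~\ref{lem:v0} shows
that $\log\hat P_\tau(s_2)$ has a finite limit as $\tau\to0$, while the right side of
\eqref{Pode} has integral $O(s_2^{-\beta})$ over $[s_2,\infty)$.

If $n\ge3$ and $\ell=0$, then $\delta$ decays exponentially and \eqref{Pode} is clear.
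If $n\ge3$ and $\ell\ge1$, then Propositions~\ref{prop:ode} and \ref{prop:quant} give
\[
 (\log\hat P)'=-\alpha_0\fint|\theta_1|^{n-2}+O(s^{-1-\beta}).
\]
Here $\alpha_0=\frac k{d-2}\alpha_1$, and
$\fint|\theta_1|^{n-2}=\frac{d-2}{n+\ell-2}\fint|\theta_1|^n$ by \eqref{moments}. So
\eqref{Pode} follows from \eqref{alpha3}.

Finally let $n=2$ and $\ell\ge1$. We need a better inner bound than \eqref{sandwich}
near $V_0$. Let $z=|z|\theta$ be as there, with $|\theta_1|\ge1/s$, and let
$|x''-z|\le3L$. Since $L\asymp s^{-3/2}$, we have $|x''_1|\sim|z_1|$. Apply
\eqref{sandwich} at the scale $s-\log|x''_1|=s+O(\log s)$, in the direction of $x_1''$.
Over this range of scales, $m$ and $\kappa$ change by factors $1+o(1)$. We find that
$u^s(\cdot,x_1'')=0$ on $E(m|z_1|^2/2)$. By \eqref{V01},
$u^s(\cdot,x'')\le Ce^{-\sigma s}$ on the same set. By nondegeneracy, $u^s$, and with it
the rescaling of $v_\tau$, vanishes on $E(m|z_1|^2/4)\times B''_{2L}(z)$.

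Vanishing of $\tilde\phi_s$ is all that Lemma~\ref{lem:flux} requires of $E_-$. So where
$1/s\le|\theta_1|\le h^{1/4}$, Proposition~\ref{prop:ode} holds with
$J_-=J(|\theta_1|^2/4)$, and thus $\tilde J=1+O(\vt)$ there. The set $\{|\theta_1|<1/s\}$
has measure $O(\delta^2)$, and on the rest of $S_V$ we have \eqref{Jexp}. By
\eqref{moments},
\[
 \fint\tilde J=1+\frac{\psi(\ell/2)-\psi(k/2)}\Lambda+O(\delta s^{-\beta}).
\]
Using $\psi(1+\ell/2)=\psi(\ell/2)+2/\ell$ and \eqref{Lambda}, we obtain
\[
 (\log\hat P)'=-\frac2{\Lambda_1+2/\ell}+O(s^{-1-\beta})
 =-\frac1{\sqrt s}+\Bigl(\frac12+\frac1\ell\Bigr)\frac1s+O(s^{-1-\beta}),
\]
which is \eqref{Pode}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rates}]
We work at $s=s_*$. Let $\bar u:=r^{-2}u_\tau(r\,\cdot)$ and $y:=\tau e^{2s}P$. By
\eqref{sstar} and $N\le CP$, we have $y\asymp\vt\e$. By the definition of $\e$, we have
$|u^s-p_2|\le C\e L^{2-\sigma}$ in $B_{5L}$. Together with Lemma~\ref{lem:mode}(i) for
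$v_\tau$, this gives
\[
 |\bar u-p_2+y|\le C\vt^{3/2}\e\qquad\hbox{on }\partial B'_\eta\times B''_{4L}.
\]
Apply Lemma~\ref{lem:slice} with $z=0$, and undo the scaling. With
$\bar r:=(\tau P/\kappa)^{1/2}=o(r)$, we find
\[
 (1-o(1))\,\bar rE\subset\{u_\tau(\cdot,0)=0\}\cap B'_r\subset(1+o(1))\,\bar rE .
\]
The first inclusion gives $r_\perp\ge(1-o(1))\bar r$. By (P3) and nondegeneracy,
$u_\tau(\cdot,0)$ vanishes on the connected set $(1-o(1))r_\perp E$, so the second gives
$r_\perp\le(1+o(1))\bar r$. Thus
\begin{equation}\label{final}
 r_\perp^2\sim\frac{\tau P_\tau(s_*)}{\kappa(s_*)},\qquad
 2s_*=|\log\tau|+\log\frac{\vt\e}P+O(1).
\end{equation}

Suppose that $\ell\ge1$. Theorem~\ref{thm:obstacle} and Proposition~\ref{prop:pressure}
show that $\log(\vt\e/P)=O(\log s_*)$. Hence $s_*\sim\frac12|\log\tau|$ and
$\sqrt{s_*}=\sqrt{|\log\tau|/2}+o(1)$. If $n\ge3$, then $\kappa$ is constant. If $n=2$,
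then $\kappa\sim|E|\sqrt{s_*}/(2\pi)$. So \eqref{final} and
Proposition~\ref{prop:pressure} give (i) and (ii).

Suppose that $\ell=0$. If $n\ge3$, then (i) is immediate from \eqref{final}. If $n=2$,
then $\e\asymp e^{-\sigma s_*}$ gives $\kappa\asymp s_*\asymp|\log\tau|$, and (iii)
follows.
\end{proof}

\section{Examples}\label{sec:examples}

We use the closing of the hole of a solid torus. The idea of forcing an anomalous point
through symmetry and monotonicity comes from the appendix of \cite{FS}.

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Since $c\equiv1$, the function $\hat w:=\int_0^te^{t-t'}p\,dt'$ has positivity set
$\Omega_t$ and solves
\begin{equation}\label{what}
 \Delta\hat w=\chi_{\{\hat w>0\}}-e^t\chi_{\Omega_0}.
\end{equation}
For smooth bounded $\Omega_0$, the hitting time is continuous, and locally Lipschitz
where it is finite and positive \cite[Thm.~1.1]{CKM}. Since $w\le\hat w\le e^{(t-T)_+}w$,
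we have $\hat w=w+O(|x-x_0|^3)$ at time $T(x_0)$ near such a point $x_0$. By
nondegeneracy and continuity in $t$,
\begin{equation}\label{later}
 \hbox{if $\hat w(\cdot,t)$ vanishes near $x\notin\overline{\Omega_0}$, then }T(x)>t.
\end{equation}

\textbf{\emph{Full rank.}}
In $\R^n\times\R^\ell$, with coordinates $(\xi,y)$, take the initial patch
\[
 D_0:=\{(|\xi|-2)^2+|y|^2<1\}.
\]
By uniqueness, the solution is invariant under $O(n)\times O(\ell)$. Let $e\in\R^\ell$ be
a unit vector, let $\lambda\ge0$, and let $\hat w^\lambda$ be the reflection of $\hat w$
in $\{y\cdot e=\lambda\}$. By \eqref{what} and the shape of $D_0$, the function
$(\hat w-\hat w^\lambda)_+$ is subharmonic in $\{y\cdot e>\lambda\}$, so it vanishes there.
Hence $\hat w$ is nonincreasing in $|y|$.

The time $t_0:=T(0)$ is positive by \eqref{later}, and finite by comparison with an
expanding ball. By \eqref{later} again, $0\in\partial\Omega_{t_0}$. The blowup at $0$ is
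unique \cite{Caf}, hence invariant, and it vanishes on $\{\xi=0\}$. So it equals
$|\xi|^2/(2n)$.

Consider $F:=-\partial_e\hat w(\cdot,t_0)$ in $\Omega_{t_0}\cap\{|\xi|<1,\ y\cdot e>0\}$,
where it is nonnegative and harmonic. If $F$ vanished at some point, the strong maximum
principle would make $\hat w$ a positive constant on the ray from that point in direction
$e$. This is impossible, since $\Omega_{t_0}$ is bounded. By Lemma~\ref{lem:cone}, for
every $\gamma>0$ we have $F\ge C_\gamma^{-1}|x|^{1+\gamma}$ on an open cone. Integrating
along segments parallel to $e$ and using $\hat w=u+O(|x|^3)$, we see that $e\notin V_0$.
So the rank is $\ell$. This settles the case $\ell=k$.

\textbf{\emph{Lower rank.}}
Let $i:=k-\ell\ge1$. We keep the notation $\hat w$, $t_0$ for the solution just
constructed, where now $\ell=0$ is allowed, and we rotate $D_0$ about a distant axis.
Write points of $\R^d$ as $(X,\xi_2,\dots,\xi_n,y)$ with $X\in\R^{i+1}$, put
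$\xi_1:=|X|-R$, and take $\Omega_0^R:=\{(\xi,y)\in D_0\}$.

For $t\le t_0+1$ and large $R$, the function $\frac12(9e^{2t}-|\xi|^2-|y|^2)_+$ is a
supersolution of \eqref{HS}. By comparison \cite[Thm.~3.3]{CKM}, $\hat w^R$ is bounded
and has bounded support as a function of $(\xi,y)$, uniformly in $R$. Its gradient is
then bounded too. So in these variables it solves \eqref{what} up to the term
$\frac i{R+\xi_1}\partial_{\xi_1}\hat w^R=O(1/R)$. The maximum principle gives
$|\hat w^R-\hat w|\le C/R$.

Choose a disc $K:=\{|\xi|\le r_1,\ y=0\}$, with $r_1<1$, on which $\hat w(\cdot,t_0)$
vanishes only at $0$. Let $T^R$ attain its maximum $t_R$ over $K$ at $\xi_R$, and let
$x_R\in\R^d$ be a corresponding point. If $t>t_0$, then $\hat w(\cdot,t)>0$ on $K$. If
$t<t_0$, then $\hat w(\cdot,t)$ vanishes near $0$. By uniform convergence and
nondegeneracy, $t_R\to t_0$, and therefore $\xi_R\to0$.

By \eqref{later}, $x_R$ is a free boundary point at time $t_R$. If it were regular, its
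normal would point in the $\xi$ directions, by symmetry. Then $\hat w^R(\cdot,t_R)$ would
vanish near some point of $K$, and \eqref{later} would contradict the choice of $t_R$. So
$x_R$ is singular. The convergence to the blowup at singular points has a universal
modulus \cite[Thm.~8]{Caf}. Hence, in the $\xi$ variables, the blowup at $x_R$ tends to
$|\xi|^2/(2n)$ as $R\to\infty$. Fix $R$ so large that it is positive definite in $\xi$.

As before, $\hat w^R$ is nonincreasing in $|y|$, so the blowup vanishes on $\R^\ell$. It
also vanishes on the tangent space $\mathcal T$ of the $i$-sphere $\mathcal S$ obtained
by rotating $x_R$. Thus $V=\R^\ell\oplus\mathcal T$ has dimension $k$. For
$e\in\mathcal T$, rotation invariance gives
$|\partial_eu|\le C|x-x_R||\nabla u|\le C|x-x_R|^2$, so $\mathcal T\subset V_0$. The
argument for full rank shows that $V_0\cap\R^\ell=\{0\}$. So the rank is $\ell$.

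\textbf{\emph{The rate for $n=2$ and $\ell=0$.}}
In the last example, choose a tubular neighborhood $U$ of $\mathcal S$ such that $u>0$ on
$\overline U\setminus\mathcal S$. For small $\tau$ we have $v_\tau\ge C^{-1}$ on
$\partial U$. Also $v_\tau(x_R)=0$, and $\Delta v_\tau\le\tau^{-1}\chi_{\{u_\tau=0\}}$ in
$U$. By symmetry, $\{u_\tau=0\}\cap U$ lies within distance $r_\perp$ of $\mathcal S$.
Green's representation at $x_R$ gives
\[
 C^{-1}\tau\le\int_{\{\operatorname{dist}(\cdot,\mathcal S)\le r_\perp\}}
 \Phi_d(x-x_R)\,dx\le Cr_\perp^2|\log r_\perp| .
\]
Together with Theorem~\ref{thm:rates}(iii), this shows that
$r_\perp\asymp\tau^{1/2}|\log\tau|^{-1/2}$.
\end{proof}

\begin{thebibliography}{CKM26}

\bibitem[Caf98]{Caf} L.~A. Caffarelli, \emph{The obstacle problem revisited},
J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem[CKM26]{CKM} C.~Collins, I.~Kim and S.~Munoz, \emph{Space-time geometry of
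Hele-Shaw flow}, arXiv:2608.16509.

\bibitem[CSV18]{CSV} M.~Colombo, L.~Spolaor and B.~Velichkov, \emph{A logarithmic
epiperimetric inequality for the obstacle problem}, Geom. Funct. Anal. 28 (2018),
1029--1061.

\bibitem[DZ22]{DZ} W.~Du and J.~Zhu, \emph{Spectral quantization for ancient
asymptotically cylindrical flows}, arXiv:2211.02595.

\bibitem[ESW22]{ESW} S.~Eberle, H.~Shahgholian and G.~S. Weiss, \emph{The structure of
the regular part of the free boundary close to singularities in the obstacle problem},
arXiv:2204.03337.

\bibitem[EW20]{EW} S.~Eberle and G.~S. Weiss, \emph{Characterizing compact coincidence
sets in the obstacle problem -- a short proof}, arXiv:2005.10490.

\bibitem[FS19]{FS} A.~Figalli and J.~Serra, \emph{On the fine structure of the free
boundary for the classical obstacle problem}, Invent. Math. 215 (2019), 311--366.

\bibitem[FRT25]{FRT} G.~Fioravanti, X.~Ros-Oton and C.~Torres-Latorre, \emph{Extinction
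rates for nonradial solutions to the Stefan problem}, arXiv:2504.06971.

\bibitem[HR19]{HR} M.~Had\v zi\'c and P.~Rapha\"el, \emph{On melting and freezing for
the 2D radial Stefan problem}, J. Eur. Math. Soc. 21 (2019), 3259--3341.

\bibitem[HV97]{HV} M.~A. Herrero and J.~J.~L. Vel\'azquez, \emph{On the melting of ice
balls}, SIAM J. Math. Anal. 28 (1997), 1--32.

\bibitem[KW26]{KW} D.~Kriventsov and G.~S. Weiss, \emph{A complete classification of
singularities for radial solutions of the Stefan problem}, arXiv:2610.05434.

\bibitem[MZ98]{MZ} F.~Merle and H.~Zaag, \emph{Optimal estimates for blowup rate and
behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998), 139--196.

\bibitem[PQV14]{PQV} B.~Perthame, F.~Quir\'os and J.~L. V\'azquez, \emph{The Hele-Shaw
asymptotics for mechanical models of tumor growth}, Arch. Ration. Mech. Anal. 212
(2014), 93--127.

\bibitem[SX22]{SX} A.~Sun and J.~Xue, \emph{Generic mean curvature flows with
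cylindrical singularities I: the normal forms and nondegeneracy}, arXiv:2210.00419.

\bibitem[Sz\'e26]{Sz} G.~Sz\'ekelyhidi, \emph{Mean convex flows with surgery},
arXiv:2606.00964.

\end{thebibliography}

\end{document}
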